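\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}{Remark}
\newenvironment{proof}{\noindent{\sc Proof. }}{\hfill$\Box$\par\medskip}
\newenvironment{pfof}[1]{\par\medskip\noindent{\sc Proof of #1. }}{\hfill$\Box$\par\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\prob}{{\bf P}}
\newcommand{\expe}{{\bf E}}
\newcommand{\one}{{\bf 1}}
\newcommand{\exc}{\mathrm{Exc}}

\title{Gaussian Nodal Lines Percolate in Exceptional Planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Garban and Vanneuville \cite{gv} raised the problem of showing that the Bargmann--Fock field on $\R^3$ has exceptional planes, that is, planes which contain an unbounded nodal line. We show that such planes exist almost surely. The proof makes no use of positive correlations. It also covers white noise on $\R^3$ convolved with any smooth radial kernel of compact support, and the monochromatic random wave on $\R^d$ for every $d\geq6$. In these dimensions the nodal set of the wave therefore has an unbounded component, as predicted by Sarnak.
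\end{abstract}

\section{Introduction}

We study the zero set, or nodal set, of a smooth isotropic Gaussian field, and its sections by two dimensional planes. For the Bargmann--Fock field the section by any given plane is almost surely a union of closed loops. There are uncountably many planes, however, and we show that some of them contain an unbounded nodal line.

To be precise, let $W$ be an isonormal Gaussian process on a real Hilbert space $H$. Let $F$ be the smooth version of $F(x)=W(e_x)$, $x\in\R^d$, in one of the following cases.
\begin{enumerate}
\item[(a)] {\bf The Bargmann--Fock field.} Here $d=3$, $H=L^2(\R^3)$ and $e_x=q(\cdot-x)$ with $q(x)=(2/\pi)^{3/4}e^{-|x|^2}$. The covariance is $e^{-|x-y|^2/2}$.
\item[(b)] {\bf Fields of finite range.} This is as in (a), but $q\not\equiv0$ is any smooth radial function of compact support. It may change sign.
\item[(c)] {\bf The monochromatic random wave.} Here $d\geq6$ and $e_x(\xi)=e^{ix\cdot\xi}$. The space $H$ consists of the $w\in L^2(S^{d-1})$ with $w(-\xi)=\overline{w(\xi)}$, where the sphere carries its uniform probability measure.
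\end{enumerate}
The set of exceptional planes is
$$\exc=\{\text{affine 2-planes }\Pi:\ \Pi\cap\{F=0\}\text{ has an unbounded component}\}.$$

\begin{thm}\label{main}
In each of the cases (a), (b) and (c),
$$\prob(\exc\neq\emptyset)=1.$$
In particular $\{F=0\}$ has an unbounded component almost surely.
\end{thm}

\begin{remark}
The direction of the plane is random. We do not prove the finer conjecture of \cite{gv} that the heights of the horizontal exceptional planes form a set of dimension $2/3$. Nor does the proof reach the monochromatic wave in dimensions $3$, $4$ and $5$.
\end{remark}

Alexander \cite{alex} proved a general theorem which implies that the nodal lines of the planar Bargmann--Fock field are bounded, and Beffara and Gayet \cite{bg} obtained box crossing estimates for them. Garban and Vanneuville proved that this field is noise sensitive. They named case (a) of Theorem \ref{main} as a long-term goal and suggested integrating over the angle of the plane \cite{gv}. That device goes back to Benjamini and Schramm \cite{bs}, who found exceptional planes for continuum percolation in $\R^4$.

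Duminil-Copin, Rivera, Rodriguez and Vanneuville \cite{drrv} proved that there is an unbounded nodal hypersurface, and an unbounded level set at every nearby level, when $d\geq3$. Their theorem is for a class of positively correlated fields with fast decay which includes (a). It does not place an unbounded nodal line in a plane. The fields in (b) need not be positively correlated, and the covariance in (c) oscillates and decays slowly. Sarnak has conjectured that the nodal set of the monochromatic wave percolates for all $d\geq3$; see \cite{drrv}. The closest result known to us is that of Rivera \cite{rivera}, who treats sufficiently large $d$ by comparison with the Bargmann--Fock field.

Our starting point is Hoffman's proof that dynamical random walk on $\Z^2$ has exceptional times of transience \cite{hoffman}. Two of his walks may be strongly correlated up to a scale set by the distance between their parameters. Beyond that scale they are nearly independent, so the second moment of an average over the parameter can be controlled one scale at a time. We use this idea with planes in place of times. We also borrow from Aizenman and Burchard \cite{ab} the observation that a curve without straight runs is polynomially longer than its diameter. The binary trees of bad events in Section \ref{sec:thm} follow the renormalization scheme of Sznitman \cite{sznitman}.

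\section{Outline}

We identify $\R^2$ with the plane of the first two coordinates, and $B(y,r)$ is always a closed disc in this plane. The isometries of $\R^d$ act on $H$ by orthogonal maps which permute the $e_x$, and hence they act on random variables. For a closed subspace $V\subset H$, the notation $\expe(\cdot|V)$ and the term $V$-measurable refer to the $\sigma$-field of $\{W(v):v\in V\}$.

In each case we define a subspace $U\subset H$ and orthogonal projections $Q_r$, $r\geq1$.
\begin{enumerate}
\item[(a)] Let $\{h_\alpha\}$ be the Hermite basis of $L^2(\R^3)$, scaled so that $h_0=q$. Then $U$ is the closed span of the $h_\alpha$ with $\alpha_3=0$, and $Q_r$ projects onto the span of those with $|\alpha|\leq100r^2$.
\item[(b)] Let $q$ vanish outside $\{|X|\leq b\}$. Then $U=L^2(\R^2\times[-b,b])$, and $Q_r$ is multiplication by the indicator of $\{|X|\leq r+b\}$.
\item[(c)] The space $U$ consists of the functions of $(\xi_1,\xi_2)$, and $Q_r$ projects onto the spherical harmonics of degree at most $r^{2/5}$.
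\end{enumerate}
Let $P$ be the projection onto $U$. The space $U$ is invariant under translations of $\R^2$, and $F|_{\R^2}$ is $U$-measurable. The projections $Q_r$ increase with $r$ and commute with $P$ and with $O(d)$.

Put $V_r=Q_rU$. We call its translate $V_r(y)$ by $y\in\R^2$ the {\bf window} with center $y$ and radius $r$, and we write $F_{y,r}(x)=\expe(F(x)|V_r(y))$. The {\bf overlap} of two windows is the supremum of $|\langle w,w'\rangle|$ over unit vectors $w$ in the first and $w'$ in the second. Set $s=1$ in cases (a) and (b), and $s=6/5$ in case (c). The following lemma collects what we need to know about windows.

\begin{lemma}\label{summary}
There are constants $C$ and $A\geq2$ such that the following hold for all $r,r'\geq1$.
\begin{enumerate}
\item\label{moment} If $f\in L^2$ is $U$-measurable and $\expe(f|V_r)=0$, then its Haar average $Z=\int_{O(d)}\rho f\,d\rho$ satisfies
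$$\expe(Z^2)\leq Cr^{-s}\,\expe(f^2).$$
\item\label{overlap} If $|y-y'|\geq A\max(r,r')$, then the overlap of $V_r(y)$ and $V_{r'}(y')$ is at most $C|y-y'|^{-1/2}$.
\item\label{approx} In cases (a) and (b), $\expe\big(\sup_{B(y,r)}|F-F_{y,r}|^2\big)\leq Cr^{-20}$.
\end{enumerate}
\end{lemma}

Part \ref{moment} is the second moment estimate at scale $r$. In \cite{hoffman} the scales are put together by the Markov property, which is not available for nodal lines. We therefore use the estimate in its adjoint form.

Suppose it is unlikely that some plane through $y$ contains a long nodal line starting near $y$. Let $g(y)$ be the conditional probability of this event given $U$. Then $g=1$ along every long nodal line in $\R^2$. By part \ref{moment}, the set where $g=1$ is covered by sets indexed by the scales $r$, where the set at scale $r$ has density about $r^{-s}$ and is determined by windows of radius $r$. Such sets are too thin to cover a long curve if $s>1$. If $s=1$ they are too thin to cover a long curve without straight runs. So long nodal lines in $\R^2$ are very rare, and this contradicts the symmetry between $F$ and $-F$.

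Section \ref{sec:lemma} contains the proof of Lemma \ref{summary}, and Section \ref{sec:thm} carries out the argument just described. The letters $c$ and $C$ denote positive constants that depend only on the field and may change between occurrences.

\section{Proof of Lemma \ref{summary}}\label{sec:lemma}

We first treat linear functionals. Let
$$\bar P=\int_{O(d)}\rho P\rho^{-1}\,d\rho.$$
This positive operator commutes with $Q_r$.

\begin{lemma}\label{linear}
We have $\bar P(I-Q_r)\leq Cr^{-s}(I-Q_r)$.
\end{lemma}

\begin{proof}
Let $u$ be uniform on $S^2$, so that $X\cdot u$ is uniform on $[-|X|,|X|]$. In case (b), $\bar P$ is multiplication by $\prob(|X\cdot u|\leq b)\leq b/|X|$, which gives the claim.

In case (c), let $H_n$ be the space of spherical harmonics of degree $n$. The operator $P$ is the average over $O(d-2)$. The spherical polynomials of degree at most $n$ that it fixes are the polynomials of degree at most $n$ in $\xi_1,\xi_2$. So $P$ has rank $n+1$ on $H_n$. By Schur's lemma $\bar P$ acts on $H_n$, $n\geq1$, as the scalar
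$$\frac{n+1}{\dim H_n}\leq Cn^{3-d}\leq Cn^{-3}.$$
For $n>r^{2/5}$ this is at most $Cr^{-6/5}$.

In case (a), $P$ projects onto a Gaussian in the variable $X_3$. Thus $P\leq C(1+X_3^2)^{-1}$ by the Cauchy--Schwarz inequality, and averaging gives $\bar P\leq C(1+|X|)^{-1}$. The operator $\bar P$ preserves the span of $\{h_\alpha:|\alpha|=n\}$. Let $w$ be a unit eigenvector in this span with eigenvalue $\lambda$, and let $v=(1+|X|)w$. Then
$$\lambda\langle v,w\rangle^2\leq\langle v,\bar Pv\rangle\leq C\langle v,w\rangle,$$
so $\lambda\leq C/\int|X|w^2$. Writing each $X_i$ in terms of raising and lowering operators gives $\int|X|^2w^2\geq cn$ and $\int|X|^4w^2\leq Cn^2$ for $n\geq1$. H\"older's inequality then yields $\int|X|w^2\geq c\sqrt n$. Hence $\lambda\leq C/r$ when $n>100r^2$.
\end{proof}

\begin{pfof}{Lemma \ref{summary}}
{\it Part \ref{moment}.} Write $Q=Q_r$. We identify the $n$th Wiener chaos with the symmetric tensors in $H^{\otimes n}$. There, conditioning on a subspace acts as the $n$th tensor power of the projection onto that subspace \cite[Chapter 4]{janson}. Let $f_n$ and $Z_n$ be the components of $f$ and $Z$. Then $f_0=0$, and $f_n$ lies in the range of the projection
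$$\Delta=P^{\otimes n}-(PQ)^{\otimes n}=\sum_{i=1}^n(PQ)^{\otimes(i-1)}\otimes P(I-Q)\otimes P^{\otimes(n-i)}.$$
Since $PQ\leq Q$ and $P\leq I$,
$$\Delta\leq\sum_{i=1}^nQ^{\otimes(i-1)}\otimes P(I-Q)\otimes I^{\otimes(n-i)}.$$
Both $Z_n$ and $Q$ are invariant under $O(d)$. When we test the right side against $Z_n$ we may therefore replace $P$ by $\bar P$. The projections $Q^{\otimes(i-1)}\otimes(I-Q)\otimes I^{\otimes(n-i)}$ add up to $I-Q^{\otimes n}$. So Lemma \ref{linear} gives $\langle Z_n,\Delta Z_n\rangle\leq Cr^{-s}\|Z_n\|^2$, with $C$ independent of $n$. Consequently
$$\|Z_n\|^2=\langle f_n,Z_n\rangle=\langle f_n,\Delta Z_n\rangle\leq(Cr^{-s})^{1/2}\|f_n\|\,\|Z_n\|.$$
Thus $\|Z_n\|^2\leq Cr^{-s}\|f_n\|^2$, and we sum over $n$.

{\it Part \ref{overlap}.} Let $t=|y-y'|$ and take $A$ large. In case (b) the two windows are orthogonal.

In case (a) we have $|h_\alpha(X)|\leq Ce^{-c|X|^2}$ whenever $|X|^2\geq C(|\alpha|+1)$ \cite[Section 1.5]{thang}. So a unit vector in either window has norm at most $Ce^{-ct^2}$ outside the ball of radius $t/2$ about the center of that window. This gives the claim.

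In case (c), let $w\in V_r$ and $w'\in V_{r'}$ be unit vectors. Then $w\overline{w'}$ is a spherical polynomial of degree at most $m=2t^{2/5}$, and its $L^1$ norm is at most one. The component of degree $n$ of $e^{i(y-y')\cdot\xi}$ is
$$i^n\,\Gamma(d/2)\,(2/t)^{d/2-1}J_{n+d/2-1}(t)$$
times a zonal harmonic bounded by $\dim H_n$. Also $|J_\nu(t)|\leq Ct^{-1/2}$ for $1/2\leq\nu\leq t/2$ \cite[Section 13.74]{watson}. Hence
$$\Big|\int e^{i(y-y')\cdot\xi}\,w\overline{w'}\,d\xi\Big|\leq Ct^{-(d-1)/2}\sum_{n\leq m}\dim H_n\leq Ct^{-(d-1)/10}\leq Ct^{-1/2}.$$

{\it Part \ref{approx}.} We may take $y=0$. In case (b), $F=F_{0,r}$ on $B(0,r)$. In case (a), for $x\in\R^2$,
$$F(x)-F_{0,r}(x)=e^{-|x|^2/2}\sum_{\alpha_3=0,\ |\alpha|>100r^2}W(h_\alpha)\frac{x^\alpha}{\sqrt{\alpha!}}.$$
If $|x|\leq r$ and $|\alpha|=n>100r^2$, then $|x^\alpha|/\sqrt{\alpha!}\leq(2er^2/n)^{n/2}\leq2^{-n}$. So the supremum has $L^2$ norm at most $\sum_{n>100r^2}(n+1)2^{-n}\leq Cr^{-10}$.
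\end{pfof}

\section{Proof of Theorem \ref{main}}\label{sec:thm}

We need three preliminary lemmas. The first takes the place of independence.

\begin{lemma}\label{product}
Let $p>1$. Consider finitely many windows, and suppose that the overlaps of each one with all the others add up to at most $p-1$. If $E_i$ is an event measurable with respect to the $i$th window, then
$$\prob\Big(\bigcap_iE_i\Big)\leq\prod_i\prob(E_i)^{1/p}.$$
\end{lemma}

\begin{proof}
Theorem 1 of \cite{cdp} concerns jointly Gaussian centered vectors $X_i$ whose block covariance matrix $(T_{ij})$ satisfies $(T_{ij})\leq p\,\mathrm{diag}(T_{ii})$. It states that $\expe\prod f_i(X_i)\leq\prod\|f_i(X_i)\|_p$ for nonnegative $f_i$. If $w_i$ lies in the $i$th window, then our assumption and the inequality $2ab\leq a^2+b^2$ give $\|\sum w_i\|^2\leq p\sum\|w_i\|^2$. This is the required condition. For windows of infinite dimension we approximate each $E_i$ by events depending on finitely many coordinates.
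\end{proof}

Let $S\subset\R^2$ be a square of side $r$ with a marked pair of opposite sides. Let $y(S)$ be a point of $\Z^2$ nearest to its center, so that $S\subset B(y(S),r)$ for large $r$. Let $X(S)$ be the event that $S\cap\{F_{y(S),r}\geq-r^{-2}\}$ has a connected subset meeting both marked sides. This event is $V_r(y(S))$-measurable.

\begin{lemma}\label{square}
In cases (a) and (b), $\prob(X(S))\leq0.6$ once $r$ is large enough.
\end{lemma}

\begin{proof}
Let $\pi(\ell)$ be the probability that $\{F\geq\ell\}$ connects the marked sides in $S$. For $\ell>0$ such a connection excludes a connection of the other two sides in $\{F\leq-\ell\}$. The two events have the same probability, so $\pi(r^{-2})\leq1/2$. By part \ref{approx} of Lemma \ref{summary}, $\prob(X(S))\leq\pi(-2r^{-2})+o(1)$.

We compare the two levels by a Cameron--Martin shift, as in \cite{mv}. Since $q$ is radial and nonzero, there is a $t$ with $\beta=\int q(X)\cos(tX_3)\,dX\neq0$. Let
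$$k(X)=\beta^{-1}\cos(tX_3)\one_{\{|X-y(S)|\leq2r\}}.$$
Then $\|k\|\leq Cr^{3/2}$, and $\langle k,e_x\rangle\geq1/2$ for all $x\in S$ if $r$ is large. Shifting $W$ by $6r^{-2}k$ raises $F$ by at least $3r^{-2}$ on $S$. It changes the probability of any event by at most $Cr^{-1/2}$. Thus $\pi(-2r^{-2})\leq\pi(r^{-2})+Cr^{-1/2}$.
\end{proof}

An {\bf $L$-arc} is a path in $\R^2$ that starts at a point $a$, stays in $B(a,L)$ and ends on the boundary of this disc. It is {\bf nodal} if $F$ vanishes on it.

\begin{lemma}\label{arcs}
Let $M\geq1$, $L\geq6M$ and $\kappa\geq0$. Let $\gamma$ be an $ML$-arc from $a$ to $b$, and suppose that some $z\in\gamma$ satisfies
\begin{equation}\label{bent}
|a-z|+|z-b|\geq(M+2\kappa)L.
\end{equation}
Then $\gamma$ contains at least $M+\kappa-4$ $L$-arcs at mutual distance at least $3$.
\end{lemma}

Note that (\ref{bent}) always holds with $\kappa=0$.

\medskip
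\begin{proof}
Let $\sigma$ be half the perimeter of the triangle $abz$, so that $(M+\kappa)L\leq\sigma\leq2ML$. Consider the discs centered at $a$, $b$ and $z$ with radii $\sigma-|b-z|$, $\sigma-|a-z|$ and $\sigma-|a-b|$. They have disjoint interiors, their radii add up to $\sigma$, and $\gamma$ joins the center of each to its boundary.

In such a disc, of radius $\ell$ say, take the concentric annuli with radii $k(L+3)$ and $k(L+3)+L$ for $0\leq k<\lfloor\ell/(L+3)\rfloor$. All these annuli are at mutual distance at least $3$. Each is crossed by $\gamma$, so each contains an $L$-arc of $\gamma$. Their number is at least $\sigma/(L+3)-3\geq\sigma/L-4$.
\end{proof}

For $R>1$, let $G_R$ be the event that for some plane $\Pi$ through the origin, $\Pi\cap\{F=0\}\cap\{|x|\leq R\}$ has a connected subset meeting both $\{|x|\leq1\}$ and $\{|x|=R\}$. By compactness this is a closed condition on $F$. It is invariant under $O(d)$ and decreasing in $R$. Fix $R$ and put $\delta=\prob(G_R)$.

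Let $M$ and $L_0$ be large powers of two, to be chosen below, and let $L_j=M^jL_0$. For $y\in\Z^2$ let $G_R(y)$ be the translate of $G_R$ by $y$, and put
$$g(y)=\prob(G_R(y)|U),\qquad g_j(y)=\prob(G_R(y)|V_{L_j}(y)).$$
Since $F|_{\R^2}$ is $U$-measurable, almost surely
\begin{equation}\label{one}
g(y)=1\ \text{ if $y$ is within distance $1$ of a nodal $L$-arc with $L>2R$.}
\end{equation}

Apply part \ref{moment} of Lemma \ref{summary} to $f=g(0)-g_j(0)$. The invariance of $G_R$ gives
$$\expe(f^2)=\expe(\one_{G_R}f)=\expe(\one_{G_R}Z)\leq\big(C\delta L_j^{-s}\,\expe(f^2)\big)^{1/2}.$$
So $\expe((g(y)-g_j(y))^2)\leq C\delta L_j^{-s}$, and $g_j(y)\to g(y)$ almost surely. Define
$$E_0(y)=\{g_0(y)\geq\tfrac14\},\qquad E_j(y)=\Big\{g_j(y)-g_{j-1}(y)\geq\frac1{4(j+1)^2}\Big\}\quad(j\geq1).$$
The event $E_j(y)$ is $V_{L_j}(y)$-measurable, and
\begin{equation}\label{rare}
\prob(E_0(y))\leq4\delta,\qquad\prob(E_j(y))\leq C\delta(j+1)^4L_{j-1}^{-s}.
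\end{equation}
If none of the $E_j(y)$ occurs, then $g(y)\leq1/2$. Our aim is to find such a point $y$ next to every long nodal arc.

In cases (a) and (b), for $y\in\Z^2$ and $r$ a power of two, define
$$T(y,r)=\Big\{\sup_{B(y,r)}|F_{y,2r}-F_{y,r}|>r^{-2}/2\Big\}.$$
This event is $V_{2r}(y)$-measurable. Part \ref{approx} of Lemma \ref{summary} gives $\prob(T(y,r))\leq Cr^{-16}$. By telescoping it also shows that, almost surely,
\begin{equation}\label{close}
\sup_{B(y,r)}|F-F_{y,r}|\leq r^{-2}\ \text{ if no $T(y,r')$ with $r'\geq r$ occurs.}
\end{equation}
In case (c) we let $T(y,r)$ be the empty event.

Set $K=6A+72$ and $\kappa=K+6$, and let
$$\mu=M+1\ \text{ in cases (a) and (b)},\qquad\mu=M-K-5\ \text{ in case (c)}.$$
We always take $M\geq\kappa$ and $L_0\geq6M$, with $M$ so large that
\begin{equation}\label{mu}
\mu>M^{2-s}.
\end{equation}

A {\bf $j$-block} is a point $x\in L_j\Z^2$. It {\bf owns} the $L_j$-arcs that start in $B(x,L_j)$. Its {\bf children} are the $(j-1)$-blocks in $B(x,3L_j)$. There are at most $N=2500M^4$ ordered pairs of children. Two children are {\bf far apart} if their distance is at least $(A+10)L_{j-1}$. Let $D_j(x)=\Z^2\cap B(x,5L_j)$, so that $D_{j-1}(x')\subset D_j(x)$ for every child $x'$.

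In cases (a) and (b) we attach a {\bf row} of squares to each pair of children $a',b'$ with $|a'-b'|\geq(M-2)L_{j-1}$. Let $r$ be the least power of two that is at least $6\sqrt{\kappa M}L_{j-1}$. The row consists of
$$\nu=\big\lfloor\sqrt M/(100A\sqrt\kappa)\big\rfloor$$
squares of side $r$. Their centers lie on the middle third of the segment $[a',b']$ and are spaced $2Ar$ apart. Their marked sides are perpendicular to this segment. For large $M$ these centers fit, and $r\leq L_j/4$.

Fix an integer $J\geq0$. We define random variables that count obstructions in a block. Let $Y_0(x)=\sum_{y\in D_0(x)}\one_{E_0(y)}$, and for $1\leq j\leq J$ let
\begin{align}
Y_j(x)={}&\sum_{x',x''}Y_{j-1}(x')Y_{j-1}(x'')+\mu^{-(j-1)}\sum_{y\in D_j(x)}\one_{E_j(y)}\nonumber\\
&+\sum_{y\in D_j(x)}\ \sum_{L_{j-1}\leq r<L_j}\one_{T(y,r)}+\sum_{\text{rows}}\ \prod_{S\text{ in the row}}\one_{X(S)}.\label{Y}
\end{align}
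The first sum is over pairs of children that are far apart, and $r$ runs over powers of two. In case (c) the second line is absent. For $j>J$ we define $Y_j(x)$ by the first sum alone.

\begin{lemma}\label{small}
One can choose $M$, $L_0$ and $\delta_0>0$, independently of $R$, so that if $\delta\leq\delta_0$ then for all $n\geq J\geq0$ and every $n$-block $x$
$$\expe(Y_n(x))\leq2^{-2^{n-J}}.$$
\end{lemma}

\begin{proof}
Expand $Y_j(x)$ as a positive combination of products of indicators. Each indicator comes with a window. By induction, a product has at most $M2^j$ factors, and their windows have centers in $D_j(x)$ and radii at most $L_j$. Any two windows in a product satisfy the hypothesis of part \ref{overlap} of Lemma \ref{summary}, because they either come from the same row or descend from two children that are far apart.

Fix one window in a product. At most $M$ others come from its row, and these are at distance at least $L_0$. At most $M2^i$ others are separated from it by a pair of $i$-blocks that are far apart, and these are at distance at least $L_i$. So its overlaps add up to at most
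\begin{equation}\label{schur}
CML_0^{-1/2}+\sum_{i\geq0}CM2^iL_i^{-1/2}\leq CML_0^{-1/2}.
\end{equation}

We now choose the constants in order. First take $M$ so large that $N(0.6)^{\nu/2}\leq1/(12N)$. By (\ref{mu}) there is a $p\in(1,2)$ with $\mu>M^{2-s/p}$. Next take $L_0$ so large that (\ref{schur}) is at most $p-1$ and Lemma \ref{square} applies to all the squares.

By Lemma \ref{product}, $\expe(Y_j(x))$ is at most the number obtained from $Y_j(x)$ by replacing every indicator $\one_E$ with $\prob(E)^{1/p}$. Let $u_j$ be the supremum of these numbers over $x$. By (\ref{rare}) we have $u_0\leq CL_0^2\delta^{1/p}$, and for $1\leq j\leq J$
$$u_j\leq Nu_{j-1}^2+CL_j^2\mu^{-(j-1)}\big(\delta(j+1)^4L_{j-1}^{-s}\big)^{1/p}+CM^2L_0^{-6}+\frac1{12N}.$$
We enlarge $L_0$ to make the third term at most $1/(12N)$. By the choice of $p$, the second term is $\delta^{1/p}$ times a bounded function of $j$. So we can choose $\delta_0$ to make both this term and $u_0$ at most $1/(12N)$.

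Induction now gives $u_j\leq1/(2N)$ for $j\leq J$. For $j>J$ we have $Nu_j\leq(Nu_{j-1})^2$, which completes the proof.
\end{proof}

\begin{lemma}\label{count}
Almost surely the following holds. Let $x$ be a $j$-block with $Y_j(x)<1$, and let $i=\min(j,J)$. Suppose that no $T(y,r)$ with $y\in D_j(x)$ and $r\geq L_i$ occurs. Then every nodal $L_j$-arc owned by $x$ passes within distance $1$ of at least $\mu^i$ points $y\in D_j(x)$ at which none of $E_0(y),\dots,E_i(y)$ occurs.
\end{lemma}

\begin{proof}
For $j=0$ no $E_0(y)$ with $y\in D_0(x)$ occurs, and every point of the plane is within distance $1$ of $\Z^2$. Now let $j\geq1$, write $L=L_{j-1}$, and let $\gamma$ be a nodal $L_j$-arc from $a$ to $b$ that is owned by $x$.

If $j\leq J$, then $Y_j(x)<1$ forces both sums in the second line of (\ref{Y}) to vanish. Therefore, for every $j$, the assumption on the events $T(y,r)$ passes to the children of $x$.

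Call a child $x'$ bad if $Y_{j-1}(x')\geq1$. No two bad children are far apart. So all arcs owned by bad children start in one disc of radius $(A+11)L$. This disc meets at most $2A+24$ annuli in each of the three families in the proof of Lemma \ref{arcs}. Hence all but at most $K$ of the $L$-arcs given by that lemma are owned by children that are not bad. The induction hypothesis applies to these arcs. As they are at mutual distance at least $3$, the sets of points that they supply are disjoint.

If $j>J$, then $M-4>K$ leaves at least one such arc, and we are done. Suppose that $j\leq J$. Then $E_j(y)$ occurs for fewer than $\mu^{j-1}$ points of $D_j(x)$. In case (c) this leaves at least $(M-4-K-1)\mu^{j-1}=\mu^j$ points, as required.

In cases (a) and (b) we claim that (\ref{bent}) holds for some $z\in\gamma$, with $\kappa=K+6$. The number of points left is then at least $(M+\kappa-4-K-1)\mu^{j-1}=\mu^j$.

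If the claim fails, then $\gamma$ lies in an ellipse with foci $a$ and $b$, all of whose points are within $\sqrt{3\kappa M}L$ of $[a,b]$. Choose children $a'$ and $b'$ within distance $L$ of $a$ and $b$. Then $\gamma$ stays within $3\sqrt{\kappa M}L$ of $[a',b']$, so it connects the marked sides of every square $S$ in the row of $a',b'$. Since $F=0$ on $\gamma$, (\ref{close}) shows that all these events $X(S)$ occur. This contradicts $Y_j(x)<1$.
\end{proof}

\begin{pfof}{Theorem \ref{main}}
We show that $\prob(G_R)>\delta_0$ for every $R$. Suppose that this fails for some $R$.

Let $n$ be large, $t=\lfloor\sqrt n\rfloor$ and $J=n-t$, so that $L_n>2R$. Suppose that an $n$-block $x$ owns a nodal $L_n$-arc. Then, up to a null set, at least one of the following happens:
\begin{enumerate}
\item $Y_n(x)\geq1$,
\item $T(y,r)$ occurs for some $y\in D_n(x)$ and $r\geq L_J$, or
\item $\bigcup_{j>J}E_j(y)$ occurs for at least $\mu^J$ points $y\in D_n(x)$.
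\end{enumerate}
Indeed, otherwise Lemma \ref{count} provides a point $y$ within distance $1$ of the arc at which no $E_j(y)$ occurs. Then $g(y)\leq1/2$, contrary to (\ref{one}).

By Lemma \ref{small}, (\ref{rare}) and Markov's inequality, the three probabilities add up to at most
$$2^{-2^t}+CM^{2t}L_J^{-14}+Cn^4M^{2t}L_0^{2-s}\left(\frac{M^{2-s}}{\mu}\right)^J.$$
By (\ref{mu}) this is summable in $n$. Every $L_n$-arc that starts in $B(0,L_{n+1})$ is owned by one of at most $CM^2$ blocks. So almost surely, for all large $n$, no nodal $L_n$-arc starts in $B(0,L_{n+1})$.

By Bulinskaya's lemma \cite[Lemma 11.2.10]{at}, zero is almost surely a regular value of $F|_{\R^2}$. The nodal set in $\R^2$ is thus a locally finite union of disjoint smooth curves. By the last paragraph all of them are closed loops. If a loop surrounds the origin and its farthest point has modulus in $[L_n,L_{n+1})$, then it contains an $L_n$-arc starting at that point. Hence only finitely many loops surround the origin. By local finiteness the same is true of every other point.

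The outermost loops therefore bound a locally finite family of disjoint closed Jordan discs which contains the whole nodal set in $\R^2$. The complement of these discs is nonempty and connected, and $F$ has a constant sign on it. This sign is invariant under translations of $\R^2$. The covariance of $F$ tends to zero at infinity, so the translations are mixing and the sign is deterministic. That is impossible, because $F$ and $-F$ have the same law.

It follows that $\prob(\bigcap_RG_R)\geq\delta_0$. On this event take a convergent subsequence of the planes witnessing $G_R$ as $R\to\infty$, together with Hausdorff limits of the connected sets in each bounded ball. The limiting plane belongs to $\exc$. Finally, by mixing, almost surely some translate of $\bigcap_RG_R$ by a point of $\Z^d$ occurs.
\end{pfof}

We close by pointing out where $d\geq6$ is used. Spherical harmonics of degree $\ell$ give a gain of $\ell^{3-d}$ in Lemma \ref{linear}, while the corresponding windows become nearly orthogonal only at distance $\ell^2$. The exponent $s$ is thus limited by $(d-3)/2$. Without part \ref{approx} of Lemma \ref{summary} our argument does not exclude straight runs, and (\ref{mu}) then requires $s>1$.

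\end{document}
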